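\documentclass[10pt,reqno]{amsart}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm,mathtools}
\usepackage{hyperref}

\newcommand{\defeq}{\mathrel{\mathop:}=}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\eps}{\varepsilon}

\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\title[Continuation Past Separation]{Steady Prandtl Layers Generically Cannot Be Continued Past Separation}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that the steady Prandtl equations with a prescribed adverse
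pressure gradient have no solution downstream of a Goldstein
singularity, as Landau and Goldstein predicted on formal grounds. The
result covers continuous weak solutions with arbitrary reversed flow.
For real-analytic pressure we decide, for every monotone Oleinik layer
that separates, whether it can be continued near the wall. It can
exactly when its separation profile is at least as fast, on the
streamlines close to the wall, as the solution with identically zero
wall shear. In an ordered one-parameter family of inflow data, the
continuable layers form a set of Hausdorff dimension zero, and a
countable set if the pressure gradient is constant. The proofs combine
time-scaling estimates of B\'enilan--Crandall type with a comparison
principle that survives flow reversal.
\end{abstract}

\maketitle

\section{Introduction}\label{sec:intro}
This paper concerns the steady Prandtl system downstream of a
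separation point. We recall the classical prediction and the rigorous
theory before stating our results. For an outer velocity $U(x)$ and a
pressure $p(x)$ related by $UU'=-p'$, the system is
\begin{equation}\label{eq:prandtl}
\begin{split}
 &uu_x+vu_y-u_{yy}=-P(x),\qquad u_x+v_y=0,\qquad x,y>0,\\
 &u|_{y=0}=v|_{y=0}=0,\qquad \lim_{y\to\infty}u=U(x),\qquad u|_{x=0}=u_0,
\end{split}
\end{equation}
where $P\defeq p'$. If $P>0$, the wall shear $\lambda(x)\defeq u_y(x,0)$
may reach zero at a station $x^*$, the separation point.
Landau~\cite[\S40]{LL} and Goldstein~\cite{Goldstein} argued that the
solution is in general singular there. Goldstein's expansion gives
\begin{equation}\label{eq:goldstein}
 u(x^*,y)=\tfrac12P(x^*)y^2-ay^4+o(y^4),\qquad a>0,
\end{equation}
and $\lambda^2\sim48a(x^*-x)$. The corresponding series for $x>x^*$ is
not real, and this led to the prediction that \emph{no solution exists
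beyond $x^*$}; see also Stewartson~\cite{St58,St70}. The prediction is
the usual reason given for replacing~\eqref{eq:prandtl} by an
interactive model at separation. The formal argument, however, excludes
only solutions with an assumed expansion, and zero wall shear is not in
itself an obstacle. Catherall and Mangler~\cite{CM} computed solutions
that cross it into reversed flow, with the pressure as an unknown. The
theory of marginal separation~\cite{Ruban,SSK} describes exceptional
layers that pass it with a prescribed pressure.

\medskip\noindent
The rigorous results known to us fall into two groups. The first
concerns $x<x^*$. Oleinik~\cite{OS} constructed solutions with
$\lambda>0$, and Matsui and Shirota~\cite{MS} studied their breakdown.
E~\cite{E} announced a separation theorem obtained with Caffarelli.
Dalibard and Masmoudi~\cite{DM} proved the square-root law for $P=1$ and
a class of prepared data. Shen, Wang, and Zhang~\cite{SWZ} proved
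$\lambda\leq C(x^*-x)^{1/4}$ for monotone data, and Duong, Ghoul, Iyer,
and Maekawa~\cite{DGIM} recently studied separation beyond the
square-root law. The breakdown in these results is that of the
\emph{attached} solution, which leaves open a continuation with reversed
flow. The second group treats reversed flow as a forward--backward
parabolic problem near particular profiles that already change
sign~\cite{IM,DMR}. We know of no theorem that decides whether a
separating layer can be continued. This is the downstream part of the
problem of Oleinik and Samokhin~\cite[p.~501]{OS} on the structure of
solutions near a separation point.

\medskip\noindent
Our approach comes from the work of Porteous, Gamba, and
Huang~\cite{PGH} on the plasma-wave equation
$u_t=\rho uu_{xx}+\rho gu$. They adapt the time scaling of B\'enilan and
Crandall~\cite{BC} to a lower-order term and obtain a one-sided bound on
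$u_t$. From it they deduce semiconvexity and persistence of positivity,
and they lift the scalar solution to the original system. The von Mises
form of~\eqref{eq:prandtl}, for $w=u^2$ as a function of $x$ and the
stream function $\psi$, is a degenerate diffusion of the same kind:
\begin{equation}\label{eq:vm}
 w_x=\sqrt w\,w_{\psi\psi}-2P(x).
\end{equation}
The scaling $w\mapsto\theta^2w(\theta x,\psi)$ preserves its diffusion
term and multiplies the pressure gradient by $\theta^3$. We use this to
obtain estimates that remain valid as $\lambda\to0$.

\medskip\noindent
We prove the prediction of Landau and Goldstein for every smooth
adverse pressure (Theorem~\ref{thm:goldstein}). For analytic pressure we
give a necessary and sufficient condition for continuation
(Theorem~\ref{thm:criterion}), and we show that it fails for generic
inflow data (Theorem~\ref{thm:generic}). The last two results assume no
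expansion on either side of $x^*$.

\subsection{Notation}\label{sub:notation}
Throughout, $p\in C^\infty([0,L])$, and $P>0$ and $U>0$ on $[0,L]$. Set
\[
 K\defeq1+\max(|P'|/P),\qquad k\defeq1/\max P.
\]
The letters $c,C$ denote positive constants, and $f\asymp g$ means
$cg\leq f\leq Cg$. For a stream function $\phi(x,\eta)$ put
\[
 \cP[\phi]\defeq\phi_\eta\phi_{x\eta}-\phi_x\phi_{\eta\eta}-\phi_{\eta\eta\eta}+P.
\]
Where $\phi_\eta>0$, the \emph{von Mises transform} of $\phi$ is defined
by $w(x,\phi)=\phi_\eta^2$, and
\begin{equation}\label{eq:residual}
 w_x-\sqrt w\,w_{\psi\psi}+2P=2\cP[\phi].
\end{equation}
We write $q\defeq\sqrt w$, so that~\eqref{eq:vm} reads
\begin{equation}\label{eq:q}
 q_x=(qq_\psi)_\psi-P/q.
\end{equation}
Where $q(x,\cdot)$ is strictly increasing, $\Psi(x,\cdot)$ denotes its
inverse. Thus $\Psi(x,r)$ is the value of the stream function at speed
$r$, and a faster flow has a smaller $\Psi$.

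Let $\cK$ be the set of $u_0\in C_b^{3,\alpha}([0,\infty))$, $\alpha>0$, with
\[
 u_0(0)=0,\quad u_0'(0)>0,\quad u_0'\geq0,\quad u_0(\infty)=U(0),\quad
 u_0''-P(0)=O(y^2).
\]
We use Oleinik's theory~\cite[Theorem~2.1.1]{OS} in the form collected
in~\cite[Section~2]{SWZ}; the second statement is~\cite[Lemma~4]{MS}.
\begin{itemize}
\item[(O1)] For $u_0\in\cK$ there is a solution of~\eqref{eq:prandtl} on a
maximal interval $[0,T)$, $T\leq L$, with $\lambda>0$ and $u_y\geq0$. On
$[0,X]\times[0,\infty)$, $X<T$, the functions $u,u_y,u_{yy}$ are bounded
and continuous, and $u_x,v$ are locally bounded and continuous.
\item[(O2)] If $w_\psi(x_1,\cdot)\geq c_0>0$ on $[0,\psi_1]$, this solution
extends past $x_1$, within $[0,L]$, by a length depending only on
$c_0$, $\psi_1$, $\min U$, and $\max P$.
\end{itemize}
We call this solution a \emph{layer}, and we say that it
\emph{separates} at $x^*=T$ if $T<L$. By (O1), on $[0,X]$ we have
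$w\asymp\min(\psi,1)$, the functions $w_\psi=2u_y$ and
$w_x=2(u_{yy}-P)$ are bounded and continuous, and $w_x=0$ at the wall.
By interior regularity, $w$ is smooth for $x,\psi>0$.

\subsection{Main Results}\label{sub:results}
We allow flow through the wall in the next definition, in order to
measure how far a continuation is from existing.

\begin{definition}\label{def:continuation}
Let $u_*(y)$ be a continuous profile and $x^*<L$. A \textbf{continuation
of $u_*$ with suction $m$} consists of a rectangle
$R=[x^*,X]\times[0,Y]$, with $X>x^*$ and $Y>0$, and functions
$u\in C(R)$, $m\in C([x^*,X])$ such that
\[
 u(x^*,\cdot)=u_*,\qquad u(\cdot,0)=0,\qquad m(x^*)=0.
\]
With $\psi\defeq m(x)+\int_0^yu\,dy'$ and $v\defeq-\psi_x$, we require in
the interior of $R$ that $u_y\in L^2_{loc}$, $v\in L^1_{loc}$, and
\begin{equation}\label{eq:weak}
 \partial_x(u^2)+\partial_y(uv)-u_{yy}=-P\quad\text{in the sense of distributions}.
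\end{equation}
A \textbf{continuation} is one with $m\equiv0$.
\end{definition}

The rectangle may be arbitrarily small. Nothing is assumed about the
sign of $u$, about its downstream or outer values, or about the size of
$v$ and $u_y$ as $x\downarrow x^*$.

\begin{theorem}[No Solution Past a Goldstein Singularity]\label{thm:goldstein}
A continuous profile of the form~\eqref{eq:goldstein} has no
continuation. More precisely, there is $c=c(a,p)>0$ such that every
continuation with suction satisfies
\[
 m(x)\geq c\,(x-x^*)^{5/4}\qquad\text{for $x>x^*$ close to $x^*$}.
\]
\end{theorem}

To treat general layers we need the following estimate, whose constant
is unaffected by the decay of the wall shear.

\begin{proposition}[One-Sided Bound]\label{prop:bc}
Every layer satisfies $q_x\geq-M$ on $[0,T)\times(0,\infty)$, where
\[
 M\defeq e^{4KL/3}\Bigl(1+\sup_{y>0}\Bigl(\frac{P(0)-u_0''}{u_0}+Ku_0\Bigr)_{\!+}\Bigr).
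\]
\end{proposition}

It follows that a separating layer has a limit profile
$u_*=u(x^*,\cdot)$ (Corollary~\ref{cor:profile}). A continuation of the
layer means a continuation of $u_*$.

Suppose now that $p$ is real analytic on $[0,L]$. The line $\eta=0$ is
noncharacteristic for $\cP[\phi]=0$. The Cauchy--Kovalevskaya theorem
therefore gives a unique analytic solution $\phi^\circ$ near
$[0,L]\times\{0\}$ with zero Cauchy data. This \emph{zero-shear solution}
satisfies $\phi^\circ=P(x)\eta^3/6+O(\eta^7)$, and it equals $P\eta^3/6$
if $P$ is constant. Let $w^\circ$ and $\Psi^\circ$ be associated with it.
We call a separating layer \textbf{slow}, \textbf{neutral}, or
\textbf{fast} if
\[
 w(x^*,\psi)-w^\circ(x^*,\psi)
\]
is respectively negative, zero, or positive for all small $\psi>0$.

\begin{theorem}[Continuation Criterion]\label{thm:criterion}
Let $p$ be real analytic.
\begin{enumerate}
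\item[(i)] Every separating layer is slow, neutral, or fast. If $P$ is
constant, it is not neutral.
\item[(ii)] A separating layer has a continuation if and only if it is
not slow.
\item[(iii)] A fast layer extends continuously to a strip
$[0,X]\times[0,\infty)$ with $X>x^*$, in such a way that for $x^*<x<X$ it
solves~\eqref{eq:prandtl} classically and $\lambda>0$.
\end{enumerate}
\end{theorem}

Let $w_0$ be the transform of some $u_0\in\cK$, and let
$h\in C_c^\infty((0,\infty))$ be nonnegative and not identically zero. An
\emph{ordered family} consists of the layers with data
\[
 w_0^s=w_0+sh,\qquad s\in I,
\]
where $I$ is a compact interval such that each $w_0^s$ is nondecreasing.
These data correspond to profiles in $\cK$, and one constant $M$ serves
for all of them. If $h$ is supported where $w_0'>0$, then $I$ can be
taken to be a neighborhood of $0$.

\begin{theorem}[Generic Nonexistence]\label{thm:generic}
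Let $p$ be real analytic. In any ordered family, the set of $s$ for which
the layer separates and has a continuation has Hausdorff dimension zero.
If $P$ is constant, this set is at most countable.
\end{theorem}

\begin{corollary}[Explicit Data]\label{cor:explicit}
Let $P$ be constant and $u_0\in\cK$. The layer separates before $U$
vanishes. If $2u_0^3-9P\bigl(\int_0^yu_0\bigr)^2$ changes sign only once on
$(0,\infty)$, the layer has no continuation. This applies whenever
\[
 u_0''\leq P\ \text{ on }(0,\infty),\qquad\text{or}\qquad
 u_0^2\geq\tfrac32\,u_0'\int_0^yu_0\ \text{ on }(0,\infty).
\]
\end{corollary}

The first class contains the data of Dalibard and Masmoudi~\cite{DM}.
The second condition is the one of Caffarelli and E~\cite{E}.

\begin{remark}[Navier--Stokes Flows]
Write steady no-slip Navier--Stokes flows in boundary-layer variables and
let the viscosity tend to zero. Suppose that $u$ converges uniformly on
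$R$, that $v$ and $u_y$ stay bounded in $L^2_{loc}$ of the interior, and
that the pressure converges to $p$ in distributions. The limit is then a
continuation of its trace at $x^*$. Hence no such family exists when the
trace is of the form~\eqref{eq:goldstein} or comes from a slow layer.
\end{remark}

\begin{remark}[Scope]
The fast case corresponds to marginal separation~\cite{Ruban,SSK}. We do
not construct inflow data of this type, and we do not claim that their
continuation is unique. In the neutral case we obtain a continuation only
near the wall. Theorems~\ref{thm:criterion} and~\ref{thm:generic} do not
cover nonanalytic pressure or nonmonotone inflow.
\end{remark}

\subsection{Strategy of Proof}
Section~\ref{sec:attached} contains the time-scaling estimates modeled
on~\cite{PGH,BC}. In differential form they give
Proposition~\ref{prop:bc}. In finite form they show that larger data
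separate strictly later.

Comparison arguments for attached layers go back to Nickel~\cite{Nickel}
and Oleinik. Once the flow reverses, $u$ is no longer a function of
$\psi$. We observe in Section~\ref{sec:nonexistence} that every forward
branch still lies below a supersolution of~\eqref{eq:vm}, provided the
supersolution is also defined for negative $\psi$ and has zero shear at
the edge of its support. For a Goldstein or slow profile this edge can be
made to advance into $\psi>0$. The fluid then cannot move forward on any
streamline near $\psi=0$, which is incompatible with $\psi_y=u$.

In Section~\ref{sec:criterion}, Sturm's zero-number theorem gives the
three types. The same barriers with the opposite sign show that every
layer above a fast one travels a fixed distance beyond $x^*$. Fast layers
are therefore jump points of the monotone map $s\mapsto T(s)$, and
Section~\ref{sec:generic} concludes from this. The view of continuable
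solutions as thresholds was suggested by the results of Porretta and
Souplet~\cite{PS} on viscous Hamilton--Jacobi equations.
Appendix~\ref{app:wall} contains two estimates at the wall.

\section{Attached Layers}\label{sec:attached}
Subsection~\ref{sub:bc} proves Proposition~\ref{prop:bc} and constructs
the separation profile. Subsection~\ref{sub:strict} compares the
separation points of ordered layers.

\subsection{The One-Sided Bound}\label{sub:bc}
\begin{proof}[Proof of Proposition~\ref{prop:bc}]
Fix $X<T$ and let $z\defeq q_x=(u_{yy}-P)/u$. By (O1) and
Lemma~\ref{lem:wall}, $z$ is bounded and continuous on
$[0,X]\times[0,\infty)$ and vanishes at $\psi=0$. The linearization
of~\eqref{eq:q} is
\[
 \cA f\defeq f_x-qf_{\psi\psi}-2q_\psi f_\psi-\beta f,\qquad
 \beta\defeq q_{\psi\psi}+P/q^2.
\]
We compute $\cA z=-P'/q$ and $\cA q=-z-3P/q$. The second identity is the
infinitesimal form of the time scaling, and it absorbs the singular
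source in the first: $Z\defeq z-Kq$ satisfies
\begin{equation}\label{eq:Z}
 \cA Z=Kz+(3KP-P')/q\geq KZ.
\end{equation}
To control $\beta$, put $S\defeq(qq_\psi)^2-2Pq$. Equation~\eqref{eq:q}
gives
\begin{equation}\label{eq:S}
 \beta=\frac{q^2z-S}{q^3},\qquad S=\lambda^2+\int_0^\psi z\,w_\psi\,d\psi'.
\end{equation}
Suppose $Z(x,\psi')\geq Z(x,\psi)$ for all $\psi'\leq\psi$. Since
$w_\psi\geq0$, we obtain $S\geq Zq^2+\frac23Kq^3$ at $(x,\psi)$, and hence
\begin{equation}\label{eq:beta}
 \beta(x,\psi)\leq K/3.
\end{equation}

Let $\chi(\psi)$ be smooth, nondecreasing, and unbounded, with $\chi=0$ on
$[0,1]$ and $\chi',\chi''$ bounded. Choose
$B>\sup|q\chi''+2q_\psi\chi'|$, and for $\eps>0$ set
\[
 F\defeq e^{-4Kx/3}Z+\eps(\chi+Bx).
\]
Suppose $\min F<-\sup Z(0,\cdot)_-$. The minimum is attained at a point
with $x,\psi>0$ and $Z<0$. Since $\chi$ is nondecreasing,
\eqref{eq:beta} holds there. By~\eqref{eq:Z},
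\[
 0\geq F_x-qF_{\psi\psi}-2q_\psi F_\psi>e^{-4Kx/3}(\beta-K/3)Z\geq0,
\]
a contradiction. Letting $\eps\to0$ gives $z\geq Z\geq-M$.
\end{proof}

\begin{corollary}[The Separation Profile]\label{cor:profile}
Let $r_1\defeq\min P/(2M)$. On $[0,T)$ we have $U\geq2r_1$,
$w_{\psi\psi}\geq-2M$, and
\begin{gather}
 u_y^2\geq\lambda^2+Pq\quad\text{and}\quad w_{\psi\psi}\geq0
 \qquad\text{where }q\leq2r_1,\label{eq:shear}\\
 c\min(\psi^{4/3},1)\leq w\leq C\min(\psi,1).\label{eq:bounds}
\end{gather}
The constants are uniform in an ordered family. If the layer separates,
then $\lambda\to0$ as $x\uparrow x^*$, and $w$ is smooth on
$(0,x^*]\times(0,\infty)$. Moreover $u$ is continuous on
$[0,x^*]\times[0,\infty)$, and $\Psi$ is continuous on
$[0,x^*]\times[0,r_1]$.
\end{corollary}
\begin{proof}
Integrate $q_x\geq-M$ in $x$ and let $\psi\to\infty$ to get
$-P/U=U'\geq-M$. Next, $w_{\psi\psi}=2(z+P/q)$, and~\eqref{eq:S} gives
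$S\geq\lambda^2-Mq^2$. This proves semiconvexity and~\eqref{eq:shear}.
Hence $(q^{3/2})_\psi\geq\frac32\sqrt P$ while $q\leq2r_1$, which gives
the lower bound in~\eqref{eq:bounds}. The upper bound follows from
$w\leq U^2$ and the maximum principle for $w-\psi\sup w_0'$.

Let the layer separate. If $\lambda(x_n)\geq c$ along a sequence
$x_n\uparrow x^*$, then \eqref{eq:shear}, \eqref{eq:bounds}, and (O2)
contradict maximality. By~\eqref{eq:bounds}, equation~\eqref{eq:vm} is
uniformly parabolic away from $\psi=0$, so the interior H\"older and
Schauder estimates~\cite{Lieberman} hold up to $x^*$. Finally,
\begin{equation}\label{eq:height}
 y(x,\psi)=\int_0^\psi w(x,\psi')^{-1/2}\,d\psi'
\end{equation}
is continuous up to $x^*$ by~\eqref{eq:bounds} and dominated convergence.
Inverting the strictly increasing maps $y(x,\cdot)$ and, near the wall,
$q(x,\cdot)$ gives the last assertions.
\end{proof}

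\subsection{Strict Comparison}\label{sub:strict}
\begin{lemma}[Comparison]\label{lem:comparison}
Let $w_1$ be a classical subsolution and $w_2$ a classical supersolution
of~\eqref{eq:vm} on $[x_1,x_2]\times[0,\psi_1]$, with $\psi_1\leq\infty$.
Suppose $w_j\asymp\min(\psi,1)$ for $j=1,2$, and that
$q_j\partial_\psi^2w_j$ is bounded for one $j$. There is $B$, depending
only on this bound and on the lower bounds for $w_1,w_2$, such that
$e^{-Bx}(w_1-w_2)_+/\sqrt\psi$ is at most its supremum over
$\{x=x_1\}\cup\{\psi=\psi_1\}$.
\end{lemma}
\begin{proof}
Let $i$ be the other index. Then $V=w_1-w_2$ satisfies
$V_x\leq q_iV_{\psi\psi}+bV$, where $b=\partial_\psi^2w_j/(q_1+q_2)$ and
$|b|\leq C/\min(\psi,1)$. For large $B$ we have
$B+q_i/(4\psi^2)-b>0$, so $e^{Bx}\sqrt\psi$ is a strict supersolution of
this linear equation. Since $V/\sqrt\psi\to0$ at $0$ and at $\infty$, the
maximum principle applies to the quotient.
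\end{proof}

\begin{proposition}[Larger Data Separate Later]\label{prop:strict}
Let $w$ and $\tilde w$ be layers with $\tilde w_0\geq w_0$ and
$\tilde w_0\not\equiv w_0$. If $w$ separates at $x^*$, then
$\tilde T>x^*$ and $\tilde w\geq w$ on $[0,x^*]$.
\end{proposition}
\begin{proof}
Lemma~\ref{lem:comparison} gives $V\defeq\tilde w-w\geq0$ while both
exist. Hence $\tilde\lambda\geq\lambda$ and $\tilde T\geq x^*$. By the
strong maximum principle, $V>0$ on $(0,x^*]\times(0,\infty)$. Fix
$x_1\in(0,x^*)$ with $K(x^*-x_1)\leq\frac12$.

By~\eqref{eq:shear}, $V_x\geq\tilde qV_{\psi\psi}$ near the wall, and
$\tilde q\geq c\sqrt\psi$ there for $x\leq x_1$. For small $\psi_2$, the
function $\psi+\psi^{5/4}-(x_1-x)$ is a subsolution of this linear
equation on $[x_1-2\psi_2,x_1]\times[0,\psi_2]$. It is nonpositive on the
initial side and on the wall. A small multiple of it therefore lies below
$V$, and so
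\begin{equation}\label{eq:hopf}
 V(x_1,\psi)\geq c\psi\qquad\text{for }0\leq\psi\leq1.
\end{equation}

For small $\tau>0$ and $x\in[x_1,x^*]$, define
\[
 \theta\defeq1+K\tau,\qquad x_\tau\defeq x_1-\tau+\theta(x-x_1),\qquad
 w^\tau(x,\psi)\defeq\theta^2w(x_\tau,\psi).
\]
Then $x-\tau\leq x_\tau\leq x-\tau/2$, so $P(x_\tau)\geq e^{-K\tau}P(x)$ and
\[
 w^\tau_x-\sqrt{w^\tau}\,w^\tau_{\psi\psi}=-2\theta^3P(x_\tau)\leq-2P(x).
\]
As $\tau\to0$, we have $w^\tau(x_1,\cdot)\to w(x_1,\cdot)$ in $C^1([0,1])$
and $w^\tau(\cdot,1)\to w(\cdot,1)$ uniformly. By~\eqref{eq:hopf} and
Lemma~\ref{lem:comparison}, $w^\tau\leq\tilde w$ on
$[x_1,x^*)\times[0,1]$ for some $\tau>0$. Thus
$\tilde\lambda(x)\geq\lambda(x_\tau)$ stays bounded away from zero as
$x\uparrow x^*$, and Corollary~\ref{cor:profile} gives $\tilde T>x^*$.
\end{proof}

\section{Nonexistence of Continuations}\label{sec:nonexistence}
We construct barriers in Subsection~\ref{sub:barriers} and compare them
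with weak solutions in Subsection~\ref{sub:reversed}.
Subsection~\ref{sub:suction} proves Theorem~\ref{thm:goldstein}.

\subsection{Barriers}\label{sub:barriers}
A \emph{base} is a smooth function $\phi^0(x,\eta)$, defined near
$[0,L]\times\{0\}$, with $\phi^0=P(x)\eta^3/6+O(\eta^5)$. For
$x_1\in[0,L]$ and $|\eps|\leq1$, put
\begin{equation}\label{eq:barrier}
 \phi^\eps\defeq\phi^0+\eps\bigl(k(x-x_1)-\eta^4\bigr).
\end{equation}
The speed and shear of $\phi^\eps$ both vanish at $\eta=0$. This edge lies
on the streamline $\psi=\eps k(x-x_1)$.

\begin{lemma}\label{lem:barrier}
There are $\eta_0,r_0,C_1>0$, depending only on the base, such that
$\phi^\eps_{\eta\eta}\asymp\eta$ on $[0,\eta_0]$,
$\phi^\eps_\eta(x,\eta_0)>r_0$, and, for $\eps\neq0$,
\begin{gather}
 \eps^{-1}\bigl(\cP[\phi^\eps]-\cP[\phi^0]\bigr)\geq\eta,
 \qquad0\leq\eta\leq\eta_0,\label{eq:gain}\\
 \bigl|\Psi^\eps(x,r)-\Psi^0(x,r)-\eps k(x-x_1)\bigr|\leq C_1|\eps|r^2,
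 \qquad0\leq r\leq r_0.\label{eq:shift}
\end{gather}
\end{lemma}
\begin{proof}
We have $\phi^\eps_{\eta\eta}=P\eta+O(\eta^2)$ uniformly. The left side
of~\eqref{eq:gain} equals
\[
 24\eta-k\phi^\eps_{\eta\eta}+12\eta^2\phi^0_x-4\eta^3\phi^0_{x\eta}
 \geq23\eta-C\eta^2.
\]
Differentiating $\Psi^\eps(x,\phi^\eps_\eta)=\phi^\eps$ in $\eps$ gives
$\partial_\eps\Psi^\eps=k(x-x_1)-\eta^4+4\eta^3\phi^\eps_\eta/\phi^\eps_{\eta\eta}$.
Since $r=\phi^\eps_\eta\asymp\eta^2$, this proves~\eqref{eq:shift}.
\end{proof}

\subsection{Comparison with Reversed Flow}\label{sub:reversed}
\begin{lemma}[Forward Branches]\label{lem:local}
Let $u$ be a continuation with suction, and let $u>0$ at an interior
point of $R$. Near that point, $u(x,y)=q(x,\psi(x,y))$ for a smooth
positive solution $q$ of~\eqref{eq:q}.
\end{lemma}
\begin{proof}
On a small open box where $u\geq c$, the map $(x,y)\mapsto(x,\psi)$ is a
homeomorphism onto an open set. This defines a continuous function $q$
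with $q_\psi=u_y/u\in L^2$. Let $\zeta$ be a test function on the image
and put $\varphi=\zeta(x,\psi(x,y))$. Then
$\varphi_x=\zeta_x-v\zeta_\psi$ is integrable and $\varphi_y=u\zeta_\psi$
is continuous. By mollification, $\varphi$ is admissible
in~\eqref{eq:weak}. Since $u^2\varphi_x+uv\varphi_y=u^2\zeta_x$ and
$d\psi=u\,dy$, we obtain
\[
 \iint\bigl(-q\zeta_x+qq_\psi\zeta_\psi+P\zeta/q\bigr)\,d\psi\,dx=0.
\]
Thus $q$ is a bounded energy solution of the uniformly parabolic
equation~\eqref{eq:q}. It is smooth by the De Giorgi--Nash and Schauder
theories~\cite{Lieberman}.
\end{proof}

\begin{proposition}[Comparison Across Reversal]\label{prop:reversed}
Let $\phi^0$ be a base with $\cP[\phi^0]\geq0$ on $[0,\eta_0]$, and let
$0<\eps\leq1$. Let $u$ be a continuation with suction such that $u<r_0$
in $R$. Suppose that
\begin{equation}\label{eq:order}
 \psi\geq\Psi^\eps(x,u)\qquad\text{wherever }u>0
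\end{equation}
holds on the sides $\{x=x^*\}$ and $\{y=Y\}$. Then~\eqref{eq:order} holds
in $R$. If in addition $u(x,Y)>0$, then $m(x)\geq\eps k(x-x_1)$.
\end{proposition}
\begin{proof}
For small $\nu>0$ let $\bar\phi\defeq\phi^\eps+\nu(\eta-2\eta_0)$. Its
speed is at least $\nu$. By~\eqref{eq:gain},
\[
 \cP[\bar\phi]=\cP[\phi^\eps]+\nu\phi^0_{x\eta}\geq\eps\eta-C\nu\eta^2>0
 \qquad\text{for }0<\eta\leq\eta_0.
\]
For $\nu\leq r\leq r_0$ we also have
$\bar\Psi(x,r)\leq\Psi^\eps(x,r-\nu)-\nu\eta_0<\Psi^\eps(x,r)$.
Let $\bar w$ be the transform of $\bar\phi$, extended by $\nu^2$ to
$\psi\leq\bar\phi(x,0)$. It is $C^1$, because
$\bar w_\psi=2\bar\phi_{\eta\eta}$ and
$\bar w_x=2(\bar\phi_\eta\bar\phi_{x\eta}-\bar\phi_x\bar\phi_{\eta\eta})$
vanish at $\eta=0$.

Fix $X'<X$ and consider the compact set
\[
 A\defeq\{(x,y)\in R:\ x\leq X',\ u\geq\nu,\ \psi\leq\bar\Psi(x,u)\}.
\]
It misses the wall and the two given sides. Suppose it is nonempty, and
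choose a point $(x_0,y_0)\in A$ with $x_0$ minimal. Put
$\psi_0=\psi(x_0,y_0)$. Near this point, Lemma~\ref{lem:local} provides a
smooth solution $w$ of~\eqref{eq:vm}, and $A$ corresponds to
$\{w\geq\bar w\}$. Hence $w\leq\bar w$ near $(x_0,\psi_0)$ for
$x\leq x_0$, with equality at the point.

If $\psi_0>\bar\phi(x_0,0)$, then $w_x\geq\bar w_x$ and
$w_{\psi\psi}\leq\bar w_{\psi\psi}$ there. By~\eqref{eq:residual} this
gives $0\geq2\cP[\bar\phi]>0$. If $\psi_0\leq\bar\phi(x_0,0)$, then
$\nabla\bar w=0$ at the point, so $w_x\geq0$ and $w_\psi=0$. Moreover
$w(x_0,\cdot)\leq\nu^2=w(x_0,\psi_0)$ to the left of $\psi_0$, so
$w_{\psi\psi}\leq0$. Now~\eqref{eq:vm} gives $P\leq0$. Both cases are
impossible, so $A$ is empty. Letting $\nu\to0$ and $X'\to X$
proves~\eqref{eq:order}.

For the last claim, let $y_1\defeq\inf\{y:u(x,y)>0\}$.
By~\eqref{eq:order} and continuity,
$\psi(x,y_1)\geq\Psi^\eps(x,0)=\eps k(x-x_1)$. Since $u\leq0$ on
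$[0,y_1]$, we also have $\psi(x,y_1)\leq m(x)$.
\end{proof}

\subsection{Forced Suction}\label{sub:suction}
\begin{proposition}\label{prop:suction}
Let $\phi^0$ be a base with $\cP[\phi^0]\geq0$ for small $\eta\geq0$.
Suppose that, for all small $y>0$,
\[
 u_*(y)>0\qquad\text{and}\qquad
 e(y)\defeq\int_0^yu_*\,dy'-\Psi^0(x^*,u_*(y))>0.
\]
Then every continuation of $u_*$ with suction has $m(x)>0$ for $x>x^*$
close to $x^*$. If $e\geq c_0u_*^{5/2}$ for small $y$, then
$m(x)\geq c(x-x^*)^{5/4}$ there, with $c$ depending only on $c_0$ and the
base.
\end{proposition}
\begin{proof}
Decrease $Y$ so that the hypotheses and $u_*<r_0$ hold on $(0,Y]$. Then
decrease $X$ so that $u<r_0$ in $R$, and so that $u>0$ and
$\psi-\Psi^0(x,u)\geq e(Y)/2$ on $\{y=Y\}$. Let
$0<2\delta\leq X-x^*$ and $x_1=x^*+\delta$. By~\eqref{eq:shift},
Proposition~\ref{prop:reversed} applies as soon as
\[
 \eps\,(C_1u_*^2-k\delta)\leq e\ \text{ on }[0,Y],\qquad
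 \eps\,(C_1r_0^2+kL)\leq e(Y)/2.
\]
The first inequality is automatic near $y=0$, so both hold for small
$\eps>0$. We conclude that $m(x^*+2\delta)\geq\eps k\delta>0$. If
$e\geq c_0u_*^{5/2}$ and $\delta$ is small, we may take
$\eps=(c_0/C_1)(k\delta/C_1)^{1/4}$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:goldstein}]
Take $\phi^0=P(x)\eta^3/6-a\eta^5/10$. Then
$\cP[\phi^0]=6a\eta^2+O(\eta^4)$, which is nonnegative for small $\eta$.
Write $P_*=P(x^*)$. Any profile $u=\frac12P_*y^2-by^4+o(y^4)$ satisfies
\[
 \int_0^yu\,dy'=\Bigl(\frac2{9P_*}\Bigr)^{1/2}u^{3/2}
 \Bigl(1+\frac{18b}{5P_*^2}\,u+o(u)\Bigr).
\]
Here $b=a$ for $u_*$, and $b=a/2$ for $\phi^0_\eta(x^*,\cdot)$. Hence
$e\geq c_0u_*^{5/2}$ for small $y$, and Proposition~\ref{prop:suction}
applies.
\end{proof}

\section{The Continuation Criterion}\label{sec:criterion}
From now on $p$ is real analytic, and the base is $\phi^\circ$. We
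establish the three types, show that layers above a fast one do not
separate near $x^*$, and then prove Theorem~\ref{thm:criterion}.

\subsection{The Three Types}
We use two classical facts. First, smooth solutions of a parabolic
equation with analytic nonlinearity are analytic in the space
variable~\cite{Friedman}. This applies to $w(x^*,\cdot)$ on $(0,\infty)$,
since on a compact $\psi$-interval we can extend $w$ slightly past $x^*$
by solving a Dirichlet problem.

The second fact is Sturm's theorem~\cite{Angenent,Matano}. Let $V$ be
continuous on a compact rectangle and nonzero on its lateral sides.
Suppose $V_x=qV_{\psi\psi}+bV$, where $q,1/q,b$ are bounded, $q>0$, and
the coefficients are smooth after the initial station. Then the number of
sign changes of $V(x,\cdot)$ is nonincreasing. After the initial station,
the number of zeros is finite and nonincreasing.

\begin{proof}[Proof of Theorem~\ref{thm:criterion}(i)]
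Fix $\bar\psi>0$ such that $w^\circ$ is defined and analytic on
$[0,L]\times(0,2\bar\psi)$. The difference $V\defeq w-w^\circ$ solves
\begin{equation}\label{eq:V}
 V_x=qV_{\psi\psi}+\frac{w^\circ_{\psi\psi}}{q+q^\circ}\,V.
\end{equation}
If $V(x^*,\cdot)\equiv0$ on $(0,2\bar\psi)$, the layer is neutral.
Otherwise the zeros of $V(x^*,\cdot)$ in that interval are isolated.
Choose $\psi_1$ with $V(x,\psi_1)\neq0$ for all $x\leq x^*$ close to
$x^*$. Since $w^\circ=O(\psi^{4/3})$, we have $V>0$ near the wall, locally
uniformly in $x<x^*$. By Sturm's theorem there is $N$ such that
$V(x,\cdot)$ has at most $N$ zeros in $(0,\psi_1)$ for $x<x^*$ close to
$x^*$.

Take $n$ zeros of $V(x^*,\cdot)$ in $(0,\psi_1)$. Enclose them in disjoint
compact intervals whose endpoints are not zeros. For $x$ close to $x^*$,
each interval contains a zero of $V(x,\cdot)$, since otherwise $V$ would
keep a strict sign on it up to $x^*$ by the maximum principle. Hence
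$n\leq N$, and the layer is slow or fast.

If $P$ is constant, then $w^\circ=(9P/2)^{2/3}\psi^{4/3}$ is analytic and
unbounded on $(0,\infty)$. It cannot agree on an interval with the bounded
analytic function $w(x^*,\cdot)$.
\end{proof}

\subsection{Passage Above a Fast Layer}
\begin{lemma}[Lower Bound for the Wall Shear]\label{lem:lower}
Consider a layer, stations $x_0<X\leq T$, and
$0<r_2\leq\min(r_0/2,r_1)$. Let $\gamma>0$, and let $\omega\geq0$ be
continuous on $[0,r_2]$ and positive on $(0,r_2]$. Suppose
\[
 \Psi(x_0,\cdot)\leq\Psi^\circ(x_0,\cdot)-\omega\ \text{ on }[0,r_2],\qquad
 \Psi(\cdot,r_2)\leq\Psi^\circ(\cdot,r_2)-\gamma\ \text{ on }[x_0,X).
\]
Then for every $\delta>0$ we have $\lambda\geq c$ on $[x_0+\delta,X)$,
where $c>0$ depends only on $\delta$, $\omega$, $\gamma$, $r_2$, and $p$.
\end{lemma}
\begin{proof}
Let $x_1\in[x_0+\delta,X)$, and use $\phi^{-\eps}$
from~\eqref{eq:barrier}. By~\eqref{eq:shift}, the difference
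$\Psi^{-\eps}-\Psi$ is at least $\omega+\eps(k\delta-C_1r^2)$ on
$\{x=x_0\}$. It is at least $\gamma-C_1\eps r_2^2$ on
$\{r=r_2,\ x\leq x_1\}$. Fix $\eps>0$ so small that both quantities have a
lower bound $\mu>0$.

For small $\nu>0$ set $\underline\phi\defeq\phi^{-\eps}-\nu\eta+\kappa$.
Its speed vanishes at a height $\eta_\nu(x)\asymp\sqrt\nu$, and we use it
only for $\eta\geq\eta_\nu(x)$. Choose the constant $\kappa$ so that
$\underline\Psi(x_1,0)=0$. Then $\kappa\geq0$, because
$\underline\phi(x_1,0)=\kappa$ and $\underline\phi(x_1,\cdot)$ decreases on
$[0,\eta_\nu]$. If $\nu$ is small in terms of $\eps$ and $\mu$, then
\begin{gather*}
 \cP[\underline\phi]\leq-\eps\eta+C\nu\eta^2<0,\qquad
 \underline\Psi\geq\Psi^{-\eps}-\nu\eta_0>\Psi^{-\eps}-\mu,\\
 \frac{d}{dx}\underline\Psi(x,0)=\phi^\circ_x(x,\eta_\nu)-\eps k<0.
\end{gather*}
Hence $\Psi<\underline\Psi$ on the parabolic boundary of
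$[x_0,x_1)\times[0,r_2]$. At a first interior contact, $\underline w$ would
touch $w$ from below at positive speed. This contradicts
$\cP[\underline\phi]<0$ and~\eqref{eq:residual}. Therefore
$\Psi(x_1,\cdot)\leq\underline\Psi(x_1,\cdot)$. As $r\to0$, the two sides
are asymptotic to $r^2/(2\lambda(x_1))$ and
$r^2/(2\underline\phi_{\eta\eta}(x_1,\eta_\nu))$. It follows that
$\lambda(x_1)\geq c\sqrt\nu$.
\end{proof}

\begin{proposition}[Jump of the Separation Point]\label{prop:jump}
In an ordered family, suppose that $w^s$ separates at $x^*$ and is fast.
There is $X\in(x^*,L)$ such that $T(s')>X$ for every $s'>s$. For each
$\delta>0$, the wall shear of $w^{s'}$ has a positive lower bound on
$[x^*+\delta,X]$ that is independent of $s'$.
\end{proposition}
\begin{proof}
Write $\Psi_*=\Psi^s(x^*,\cdot)$. Choose $r_2<\min(r_0/2,r_1)$ so that
$\omega\defeq\Psi^\circ(x^*,\cdot)-\Psi_*$ is positive on $(0,r_2]$. By
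Proposition~\ref{prop:strict}, $T(s')>x^*$ and
$\Psi^{s'}(x^*,\cdot)\leq\Psi_*$. Proposition~\ref{prop:bc} then gives
\[
 \Psi^{s'}(x,r_2)\leq\Psi_*\bigl(r_2+M(x-x^*)\bigr)
 \leq\Psi^\circ(x,r_2)-\omega(r_2)/2
\]
for $x^*\leq x<\min(X,T(s'))$, where $X\in(x^*,L)$ is chosen by continuity
and does not depend on $s'$. Lemma~\ref{lem:lower} bounds the wall shear
from below on $[x^*+\delta,\min(X,T(s')))$ for every $\delta>0$. By
Corollary~\ref{cor:profile}, this excludes $T(s')\leq X$.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:criterion}}
\begin{proof}[Proof of (iii)]
Embed the fast layer $w$ in an ordered family at $s=0$, with $0$ interior
to $I$, and take $X$ from Proposition~\ref{prop:jump}. As
$s\downarrow0$, the functions $w^s$ decrease on $[0,X]$ to a limit
$\hat w$ that satisfies~\eqref{eq:bounds}. By interior estimates, $\hat w$
is a smooth solution of~\eqref{eq:vm} for $x,\psi>0$.
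Lemma~\ref{lem:comparison} gives $0\leq w^s-w\leq Cs\sqrt\psi$ on each
$[0,X']$ with $X'<x^*$. Hence $\hat w=w$ for $x\leq x^*$.

The translates $\hat w(x,\psi+n)$ increase to a solution
of~\eqref{eq:vm} that is independent of $\psi$. It equals $U^2$ for
$x<x^*$, and therefore for all $x\leq X$. Define $u$ from $\hat w$
through~\eqref{eq:height}. As in Corollary~\ref{cor:profile}, $u$ is
continuous on $[0,X]\times[0,\infty)$.

On $[x^*+\delta,X]$ we have $w^s\asymp\psi$ near the wall, uniformly in
$s$, by Proposition~\ref{prop:jump} and~\eqref{eq:shear}.
Lemmas~\ref{lem:wall} and~\ref{lem:upper} then give
$|\hat w_x|\leq C\psi^{3/4}$ near the wall on $[x^*+2\delta,X]$. We may
thus differentiate~\eqref{eq:height} in $x$, and $y_x=O(\psi^{1/4})$. The
formulas
\[
 v=uy_x,\qquad u_y=\tfrac12\hat w_\psi,\qquad u_{yy}=P+\tfrac12\hat w_x,\qquad
 u_x=\frac{\hat w_x}{2u}-u_yy_x
\]
define continuous functions up to the wall; for $u_y$ we use
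$\hat w_{\psi\psi}=O(\psi^{-1/2})$. At the wall, $v=0$ and $u_y>0$.
By~\eqref{eq:residual}, $(u,v)$ solves~\eqref{eq:prandtl} for $x>x^*$.
\end{proof}

\begin{proof}[Proof of (ii)]
A fast layer has a continuation by (iii). For a neutral layer,
\eqref{eq:height} gives $u_*=\phi^\circ_\eta(x^*,\cdot)$ near the wall, so
$\phi^\circ_\eta$ is a continuation. For a slow layer,
$\Psi(x^*,r)>\Psi^\circ(x^*,r)$ for small $r>0$.
Proposition~\ref{prop:suction}, with base $\phi^\circ$, then excludes
$m\equiv0$.
\end{proof}

\section{Generic Nonexistence}\label{sec:generic}
By Theorem~\ref{thm:criterion}, it remains to show that fast and neutral
layers are rare. We do so for ordered families and then turn to the data
of Corollary~\ref{cor:explicit}.

\subsection{Proof of Theorem~\ref{thm:generic}}
\begin{proof}
For each fast parameter $s$, let $X(s)$ be given by
Proposition~\ref{prop:jump}. The intervals $(T(s),X(s))$ are nonempty and
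pairwise disjoint, so there are at most countably many fast parameters.
This proves the theorem for constant $P$.

Let $E$ be the set of neutral parameters, and take $s'<s$ in $E$. Then
$T(s')<T(s)$ and $V\defeq w^s-w^{s'}\geq0$. The semiconvexity
$w^{s'}_{\psi\psi}\geq-2M$ gives
\[
 V_x\geq q^sV_{\psi\psi}-(2M/q^s)V.
\]
The coefficients do not involve $s'$. Choose an open interval
$J\Subset(0,\infty)$ that contains $\bar\psi$ and the support of $h$. Let
$H$ solve the corresponding linear equation on $[0,T(s)]\times J$, with
initial value $h$ and zero lateral values. Then $H>0$ for $x>0$, and
$V\geq(s-s')H$. Consequently, if $T(s')\geq T(s)/2$,
\[
 c_s(s-s')\leq V(T(s'),\bar\psi)=(w^s-w^\circ)(T(s'),\bar\psi).
\]
The equality holds because, by analyticity, a neutral profile agrees with
$w^\circ$ on all of $(0,2\bar\psi)$.

For the same reason $w^s=w^\circ$ on $\{T(s)\}\times(0,2\bar\psi)$. Both
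functions solve~\eqref{eq:vm} smoothly up to $T(s)$, so all their
$x$-derivatives agree at $(T(s),\bar\psi)$. Hence, for every $N$,
\[
 s-s'\leq C_{s,N}\bigl(T(s)-T(s')\bigr)^N.
\]
After enlarging $C_{s,N}$, this also holds when $T(s')<T(s)/2$.

Fix $N$, and let $E_n\defeq\{s\in E:C_{s,N}\leq n\}$. Divide $[0,L]$ into
$j$ equal intervals. Their preimages under $T$ cover $E_n$ by $j$ sets of
diameter at most $n(L/j)^N$. Thus each $E_n$, and hence $E$, has
Hausdorff dimension at most $1/N$. Since $N$ is arbitrary, the proof is
complete.
\end{proof}

\subsection{Explicit Data}
\begin{proof}[Proof of Corollary~\ref{cor:explicit}]
The constant $M$ stays bounded as $L$ increases to the zero of $U$. Since
$U\geq P/M$ on $[0,T)$, we have $T<L$ once $L$ is close to that zero.

The hypothesis says that $V=w-w^\circ$ changes sign once at $x=0$. For
$x<x^*$, $V$ is positive near the wall and negative for large $\psi$. By
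Sturm's theorem applied to~\eqref{eq:V}, it changes sign exactly once.
Suppose the layer is fast. Then $V(\cdot,\psi_2)>0$ on some $[x_2,x^*]$,
for some small $\psi_2$. The sign change lies beyond $\psi_2$, so $V\geq0$
on $[x_2,x^*]\times(0,\psi_2]$. By the strong maximum principle, $V>0$
there for $x>x_2$. Lemma~\ref{lem:lower}, with $x_0\in(x_2,x^*)$ and
$X=x^*$, now bounds $\lambda$ from below near $x^*$, a contradiction. By
Theorem~\ref{thm:criterion}, the layer is slow and has no continuation.

Finally, write $\psi_0=\int_0^yu_0$. If $u_0''\leq P$, then
$(u_0')^2-2Pu_0$ is nonincreasing. The function
$u_0^{3/2}-3\sqrt{P/2}\,\psi_0$ has derivative
$\frac32\sqrt{u_0}\,(u_0'-\sqrt{2Pu_0})$, so it first increases and then
decreases. The second condition says that $u_0^{3/2}/\psi_0$ is
nonincreasing. In both cases there is exactly one sign change.
\end{proof}

\appendix
\section{Estimates at the Wall}\label{app:wall}
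For a layer $w$, let
\[
 \cL f\defeq f_x-qf_{\psi\psi}-\frac{w_x+2P}{2w}\,f
\]
be the linearization of~\eqref{eq:vm}. Direct computation gives
\begin{equation}\label{eq:identities}
 \cL w_x=-2P',\qquad\cL w_\psi=0,\qquad\cL w=-\tfrac12w_x-3P.
\end{equation}
The first lemma is a version of an estimate of
Oleinik~\cite[Section~2.1]{OS}. It uses only (O1).

\begin{lemma}\label{lem:wall}
Suppose $\psi/C_0\leq w\leq C_0\psi$ and $|w_x|\leq C_0$ on
$[x_1,x_2]\times[0,\psi_1]$, with $x_2<T$. Then
$(x-x_1)|w_x|\leq A\psi^{3/4}$ there, with $A=A(C_0,\psi_1,p)$. If
$x_1=0$, then $|w_x|\leq A\psi^{3/4}$, with $A$ depending also on $u_0$.
\end{lemma}
\begin{proof}
The potential in $\cL$ is $O(1/\psi)$, whereas
$-q(\psi^\alpha)''\geq c\psi^{\alpha-3/2}$ for
$\alpha\in\{\frac14,\frac34\}$. Hence $\cL\psi^{3/4}\geq1$ and
$\cL(1+\psi^{1/4})>0$ on some $(0,\psi_2]$. The function
$f=(x-x_1)w_x$ is continuous, vanishes at $\psi=0$ and at $x=x_1$, and
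satisfies $|f|+|\cL f|\leq C$. For large $A$ and any $\eps>0$, the
inequality
\[
 \pm f<A\psi^{3/4}+\eps(1+\psi^{1/4})
\]
holds on the parabolic boundary of $[x_1,x_2]\times[0,\psi_2]$. It cannot
first fail at an interior point. Let $\eps\to0$, and enlarge $A$ to cover
$[\psi_2,\psi_1]$. If $x_1=0$, we may take $f=w_x$, since
$w_x(0,\psi)=O(\psi)$ by the definition of $\cK$.
\end{proof}

\begin{lemma}\label{lem:upper}
In an ordered family there are $\psi_1,C>0$ such that $|w^s_x|\leq C$ on
$[0,T(s))\times[0,\psi_1]$ for all $s$.
\end{lemma}
\begin{proof}
The lower bound follows from Proposition~\ref{prop:bc}. Using
\eqref{eq:bounds}, choose $\psi_1$ so that $q\leq r_1$ and $Kw\leq2P$ on
$[0,\psi_1]$. By~\eqref{eq:identities}, $G\defeq e^{Kx/2}(w_x+Kw)$
satisfies
\[
 \cL G=e^{Kx/2}\bigl(\tfrac12K^2w-3KP-2P'\bigr)\leq0.
\]
Since $w_\psi>0$ and $\cL w_\psi=0$, the quotient $G/w_\psi$ obeys the
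maximum principle. It is continuous and vanishes at the wall. On
$\{x=0\}$ and $\{\psi=\psi_1\}$ it is bounded uniformly in $s$,
by~\eqref{eq:shear}, \eqref{eq:bounds}, and the interior Schauder
estimates, which hold up to $x=0$ for our data. Hence $G\leq Cw_\psi$.
Finally, $w$ is convex on $[0,\psi_1]$, so
$w_\psi\leq w_\psi(x,\psi_1)\leq C$.
\end{proof}

\end{document}
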